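\documentclass[11pt,a4paper]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{geometry}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\x}{\mathbf{x}}
\DeclareMathOperator{\Sing}{Sing}

\title{The algebraic Hadamard quotient conjecture\\ holds in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
Divide the coefficients of an algebraic power series by those of a rational power series, over a field of characteristic zero. We prove that if the quotients lie in a finitely generated ring, then their generating series is algebraic. This was conjectured by Dimitrov, and it extends the Hadamard quotient theorem of Pourchet and van der Poorten. The proof attaches to a counterexample a nonzero number of controlled size, and shows that too many prime powers divide it. The same argument gives a quotient theorem in which the numerator is any $G$-function.
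\end{abstract}

\section{Introduction}

Let $f=\sum a_nt^n$ and $g=\sum b_nt^n$ be power series with $b_n\neq0$ for all $n$. Their \emph{Hadamard quotient} is the series $h=\sum c_nt^n$ with $c_n=a_n/b_n$. We keep this notation throughout the article. Pisot conjectured that if $f$ and $g$ are rational and all the $c_n$ are integers, then $h$ is rational. Following a sketch of Pourchet~\cite{Pourchet}, van der Poorten~\cite{vdP} proved this, with the integers replaced by any finitely generated subring of a field of characteristic zero. A detailed account is due to Rumely~\cite{Rumely}. Corvaja and Zannier~\cite{CZ} later treated the case where only infinitely many of the $c_n$ are assumed to lie in the ring.

In 2013, Dimitrov proposed the following extension to algebraic numerators.

\begin{conjecture}[{\cite[Conjecture 1.1]{Dimitrov}}]\label{conj}
If $f$ is algebraic, $g$ is rational, and the $c_n$ lie in a finitely generated ring, then $h$ is algebraic.
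\end{conjecture}

Several cases are known. The case $b_n=n+1$ is a theorem of Andr\'e~\cite{Andre}. B\'ezivin~\cite{Bezivin} obtained the conclusion over $\Q$ and over imaginary quadratic fields, under restrictions on $(b_n)$. Extending an idea of Cantor~\cite{Cantor}, Dimitrov~\cite{Dimitrov} dealt with global fields when one of the characteristic roots of $(b_n)$ is strictly larger than the others at some place. Such a place need not exist, as the roots $4\pm7i$, $8\pm i$ show. His other result does not need a dominant root, but it requires a positive density of places at which every $b_n$ is a unit, and radii of convergence of $h$ that are barely smaller than $1$. In this article, we remove all these restrictions in characteristic zero.

\begin{theorem}\label{thm:main}
Conjecture~\ref{conj} holds over every field of characteristic zero.
\end{theorem}

Most of the work takes place over a number field $K$. We use one absolute value $|\cdot|_v$ for each embedding of $K$ in $\C$ and one for each finite place, normalized so that the product formula holds. A series $\sum c_nt^n\in K[[t]]$ has \emph{finite height} if
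\[
\sum_v\log\max(1,|c_0|_v,\ldots,|c_N|_v)=O(N)\,.
\]
It is \emph{$D$-finite} if it is annihilated by a nonzero operator of $K(t)[\theta]$, where $\theta=t\frac{d}{dt}$. A \emph{$G$-function} is a $D$-finite series of finite height. Algebraic series are $G$-functions, and so are diagonals of rational functions.

\begin{theorem}\label{thm:G}
Over a number field, suppose that $f$ is a $G$-function, that $g$ is rational, and that $h$ has finite height. Then $h$ is a $G$-function.
\end{theorem}

For number fields, this is Conjecture 1.8(i) of~\cite{Dimitrov} with a rational denominator. It also implies Conjecture 1.8(iv) of~\cite{Dimitrov} for number fields (Corollary~\ref{cor:height}).

Our strategy resembles the one that Rosenfeld~\cite{Rosenfeld} used for the lonely runner conjecture. A nonzero number is attached to a counterexample, and its size is bounded in advance. The primes are then examined one at a time, each is shown to divide the number, and primes are added until the bound is exceeded. A scheme of this kind already underlies the proof of Pourchet and van der Poorten, from which we take the $p$-adic expansion of the powers of the roots and the use of the divergence of $\sum(\log p)/p$. Our number is the first nonzero value of an auxiliary recurrence, as in the work of Perelli and Zannier~\cite{PZ} and in Section~3 of~\cite{Dimitrov}.

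The obstacle is that $a_n$, unlike $b_n$, does not in general extend to a $p$-adic analytic function of $n$ along arithmetic progressions. So $p$-adic interpolation is not available. The main new step is Lemma~\ref{lem:main}, which replaces interpolation by an argument with $p$-adic differential equations. We prove Theorem~\ref{thm:G} in Section~\ref{sec:proof}, and we deduce Theorem~\ref{thm:main} in Sections~\ref{sec:nf} and~\ref{sec:all}.

\section{Upper bound on the divisibility in a counterexample}

We start with a standard reduction. After a finite extension of the field, we have for all large $n$
\begin{equation}\label{eq:b}
b_n=\sum_{i=1}^q P_i(n)\beta_i^n\,,
\end{equation}
where the $P_i$ are nonzero polynomials and the $\beta_i$ are distinct and nonzero. In characteristic zero, our hypotheses and conclusions are unaffected if we drop finitely many terms, or if we treat separately the residue classes of $n$ modulo a fixed integer. Hence, we assume from now on that \eqref{eq:b} holds for all $n\ge0$ and that the $\beta_i$ generate a torsion-free group $\Gamma$. For $n<0$, we define $b_n$ by \eqref{eq:b} and we set $a_n=c_n=0$. Then $a_n=b_nc_n$ for all $n\in\Z$.

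Until the end of Section~\ref{sec:nf}, all the data lie in a number field $K$. Multiplying $a_n$ and $b_n$ by $\ell^{n+1}$ for a suitable integer $\ell$, we may assume there that the $\beta_i$ and the coefficients of the $P_i$ are algebraic integers.

The following lemma attaches a nonzero number $F_M$ to a counterexample to Theorem~\ref{thm:G}, and limits how divisible it can be.

\begin{lemma}\label{lem:bound}
Suppose that $h$ has finite height and is not $D$-finite. There is a constant $C_1$, depending only on $h$ and $K$, with the following property. Let $s,D$ be positive integers and $S=2[K:\Q]s$. Then there are integer-valued polynomials $X_0,\ldots,X_{S-1}$ of degree less than $D$, and an integer $M\ge sD$, such that the sequence
\[
F_n=\sum_{j<S}X_j(n)c_{n-j}
\]
satisfies $F_0=\cdots=F_{M-1}=0$ and, for every finite set $\mathcal P$ of finite places,
\[
\prod_{v\in\mathcal P}|F_M|_v\ge e^{-C_1M}\,.
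\]
\end{lemma}
\begin{proof}
The implied constants depend only on $h$ and $K$. Let $N=sD$ and write $X_j(n)=\sum_{l<D}x_{jl}\binom nl$ with unknown integers $x_{jl}$. We clear denominators in the conditions $F_0=\cdots=F_{N-1}=0$ and express them in an integral basis of $K$. This gives $[K:\Q]N$ linear equations in twice as many unknowns. Their coefficients are integers of size $e^{O(N)}$, because $\binom nl\le 2^n$ and $h$ has finite height. By Siegel's lemma, there is a nonzero solution with $|x_{jl}|\le e^{O(N)}$.

The series $\sum F_nt^n$ is the image of $h$ under the nonzero operator $\sum_jX_j(\theta)t^j$, so it is not zero. Let $M\ge N$ be the first index with $F_M\ne0$. We have $|F_M|_v\le\max_{n\le M}|c_n|_v$ at the finite places, and the same bound with an extra factor $e^{O(M)}$ at the archimedean ones. Thus $\prod_{v\notin\mathcal P}|F_M|_v\le e^{O(M)}$, and the product formula gives the result.
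\end{proof}

What matters is that $C_1$ does not depend on $s$ or on $\mathcal P$. We will show that a prime $p$ contributes about $M(\log p)/p$ to $-\log\prod_v|F_M|_v$, up to a constant factor. Finitely many primes will then be enough to reach a contradiction.

\section{Finding prime powers that divide the auxiliary number}

Let us first state the results that we need on differential operators. The Gauss norm $\|\cdot\|$ of a polynomial over $\Q_p$ is the largest absolute value of its coefficients. It extends multiplicatively to $\Q_p(t)$. An element $\tau$ of a complete extension $\Omega$ of $\Q_p$ is \emph{generic} if $|P(\tau)|=\|P\|$ for all $P\in\Q_p[t]$. The elements of $\Q_p(t)$ then have no pole in the disc $|t-\tau|<1$. The \emph{generic radius} of an operator over $\Q_p(t)$ is the largest $R\le1$ such that all its solutions in $\Omega[[t-\tau]]$ converge for $|t-\tau|<R$. It does not depend on $\tau$. The same definition applies at any finite place of $K$.

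\begin{theorem}[Chudnovsky, Andr\'e--Bombieri, Katz; see \cite{Andre,DGS,Lepetit}]\label{thm:ACK}
Let $L\in K(t)[\theta]$ be a nonzero operator of minimal order that annihilates a nonzero $G$-function. Then $L$ is Fuchsian, its exponents are rational, and its generic radii $R_v$ at the finite places satisfy $\sum_v\log(1/R_v)<\infty$.
\end{theorem}

\begin{theorem}[Dwork and Robba \cite{DR}; see {\cite[Chapter IV]{DGS}}]\label{thm:DR}
Let $\partial=\frac d{dt}$, and let $\mathcal L\in\Q_p(t)[\partial]$ have order $d\ge1$ and generic radius at least $R$. For all $n\ge0$, the remainder $\sum_{j<d}g_j\partial^j$ of the right division of $\partial^n/n!$ by $\mathcal L$ satisfies $\|g_j\|\le (n+1)^dR^{-n}$ for all $j$.
\end{theorem}

In the rest of this section, $f$ is a nonzero $G$-function. By Theorem~\ref{thm:ACK}, its minimal operator can be written as
\[
L=\sum_{i=0}^rQ_i(t)\theta^i,\qquad Q_i\in K[t],\qquad Q_r(0)=1\,,
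\]
and the roots $e_1,\ldots,e_r$ of $\chi(X)=\sum_iQ_i(0)X^i$ are rational. We set $Q=Q_r$, and we fix an integer $\delta\ge1$ that bounds the degrees of the $Q_i$.

We say that a prime $p$ is \emph{good} if there is an embedding of $K$ in $\Q_p$ under which all $Q_i$ are in $\Z_p[t]$, all $e_i$ are in $\Z_p$, and all $\beta_i$ are in $\Z_p^\times$. For each good prime we fix such an embedding, and we write $|\cdot|_p$ for the corresponding absolute value and $R_p$ for the generic radius of $L$. All but finitely many of the primes that split completely in $K$ are good. These primes have positive density, so
\begin{equation}\label{eq:diverge}
\sum_{p\text{ good}}\frac{\log p}{p}=\infty\,.
\end{equation}

Our first lemma is a known consequence of the subspace theorem. It will allow us to multiply by a few terms $b_n$ at no cost.

\begin{lemma}\label{lem:b}
For every good prime $p$, we have $|b_n|_p\ge e^{-o(n)}$ as $n\to\infty$.
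\end{lemma}
\begin{proof}
We use a theorem of Evertse~\cite[Theorem 2]{Evertse}. Let $V$ be a finite set of places that contains $p$ and the archimedean places, and let $\varepsilon>0$. If $x_1,\ldots,x_q$ are integers of $K$ with no vanishing nonempty subsum, and with all conjugates of modulus at most $B$, then
\[
|x_1+\cdots+x_q|_p\prod_{i=1}^q\prod_{v\in V}|x_i|_v\gg B^{-\varepsilon}\max_i|x_i|_p\,,
\]
where the constant depends only on $K,V,q,\varepsilon$. Take $x_i=P_i(n)\beta_i^n$, and $V$ such that the $\beta_i$ are $V$-units. Since $\Gamma$ is torsion-free, the Skolem--Mahler--Lech theorem shows that no subsum vanishes for large $n$. The double product is at most $n^{O(1)}$, the maximum is at least $n^{-O(1)}$, and $B=e^{O(n)}$. As $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

We now come to the main lemma. A sequence built from $(a_n)$ that vanishes for a long time must take a $p$-adically small value at the next step.

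\begin{lemma}\label{lem:main}
Let $p$ be a good prime, let $M$ be large enough in terms of $p$ and $L$, and set
\[
k=\left\lfloor\frac{M}{16\delta rp}\right\rfloor,\qquad H_p=\max(1,|a_0|_p,\ldots,|a_{2M}|_p)\,.
\]
Let $(w_n)_{n\ge0}$ be a finite sum of sequences $Y(n)\gamma^na_{n-j}$, where $0\le j\le k$, $\gamma\in\Z_p^\times$, and $Y\in\Q_p[X]$ has degree at most $k$ and maps $\Z$ into $\Z_p$. If $w_0=\cdots=w_{M-1}=0$, then
\[
|w_M|_p\le M^{O(1)}R_p^{-rM}H_p\,p^{-k/6}\,,
\]
where the implied constant depends only on $p$ and $L$.
\end{lemma}
\begin{proof}
\emph{Reduction modulo $p^k$.} Let $\mu\subset\Z_p$ be the group of $(p-1)$-th roots of unity. Write each $\gamma$ as $\zeta(1+pz)$ with $\zeta\in\mu$ and $z\in\Z_p$, and replace $\gamma^n$ by $\zeta^n\sum_{i<k}\binom ni(pz)^i$. This turns $w_n$ into a sequence
\[
u_n=\sum_{\zeta\in\mu}\sum_{j\le k}Y_{\zeta,j}(n)\zeta^na_{n-j},\qquad\deg Y_{\zeta,j}\le2k\,,
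\]
with $|u_n-w_n|_p\le p^{-k}H_p$ for $n\le2M$. It is therefore enough to bound $u_M$, and we know that
\begin{equation}\label{eq:u}
|u_n|_p\le p^{-k}H_p\quad(n<M),\qquad |u_n|_p\le H_p\quad(n\le2M)\,.
\end{equation}
Let $U=\sum u_nt^n$. We may assume that $U\neq0$.

\emph{A differential system.} The column $\mathbf f=(f,\theta f,\ldots,\theta^{r-1}f)^T$ satisfies $\theta\mathbf f=G\mathbf f$, where $G$ is the companion matrix of $L$. The entries of $QG$ are polynomials of degree at most $\delta$, and $\chi(G(0))=0$. Let $\nu=(p-1)r$. Stack the columns $\mathbf f(\zeta t)$, $\zeta\in\mu$, into a column $\mathbf F$ of length $\nu$. Then $\theta\mathbf F=\mathbf G\mathbf F$, where $\mathbf G$ is block diagonal with blocks $G(\zeta t)$. For a row $\x\in\Q_p(t)^\nu$, set $\nabla\x=\theta\x+\x\mathbf G$, so that $\theta(\x\mathbf F)=(\nabla\x)\mathbf F$. If $\mathbf e_\zeta$ is the first basis vector of the block $\zeta$, then $U=\x\mathbf F$ with
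\[
\x=\sum_{\zeta,j}Y_{\zeta,j}(\nabla)\bigl((\zeta t)^j\mathbf e_\zeta\bigr)\,.
\]
Let $d\le\nu$ be the largest integer such that $\x,\nabla\x,\ldots,\nabla^{d-1}\x$ are linearly independent over $\Q_p(t)$. Their span is stable under $\nabla$. So there is an operator $\mathcal L(\theta)$ of order $d$ with $\mathcal L(\nabla)\x=0$.

In the block $\zeta$, each application of $\nabla$ adds a factor $Q(\zeta t)$ to the denominator and at most $\delta$ to the degree of the numerator. We have $\nu\le k$ since $M$ is large. Form the matrix with rows $\x,\ldots,\nabla^{d-1}\x$, and multiply the columns of each block $\zeta$ by $Q(\zeta t)^{3k}$. Its entries become polynomials of degree at most $k+3\delta k\le4\delta k$. Let $\Delta$ be a nonzero $d\times d$ minor of this polynomial matrix. Then
\begin{equation}\label{eq:deg}
\deg\Delta\le4\delta k\nu\le M/4\,.
\end{equation}

\emph{An equation for $U$.} Let $m=\lceil M/2\rceil$ and
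\[
\Phi(X)=\prod_{i=1}^r\binom{X-e_i}{m}=\frac1{m!^r}\prod_{j<m}\chi(X-j)\,.
\]
Let $\mathcal O$ be the ring obtained from $\Q_p[t]$ by inverting the $Q(\zeta t)$. The operator $\nabla$ preserves $\mathcal O^\nu$ and acts modulo $t$ as $\mathbf G(0)$. Hence $\chi(\nabla)$ maps $\mathcal O^\nu$ into $t\mathcal O^\nu$. Since $\nabla t^j=t^j(\nabla+j)$, the operator $\chi(\nabla-j)$ maps $t^j\mathcal O^\nu$ into $t^{j+1}\mathcal O^\nu$. It follows that $\Phi(\nabla)\x\in t^m\mathcal O^\nu$.

Let $\sum_{i<d}g_i\theta^i$ be the remainder of the right division of $\Phi(\theta)$ by $\mathcal L$. Then $\Phi(\nabla)\x=\sum_{i<d}g_i\nabla^i\x$, and Cramer's rule shows that $B_i=\Delta g_i$ lies in $t^m\mathcal O$. Multiplying by $\Delta$ and by $\mathbf F$, we obtain
\begin{equation}\label{eq:key}
\Delta\cdot\Phi(\theta)U=\sum_{i<d}B_i\,\theta^iU\,.
\end{equation}

\emph{The size of the $B_i$.} Let $\tau$ be generic and let $\mathbf Y$ be a fundamental matrix of $\theta\mathbf Y=\mathbf G\mathbf Y$ at $\tau$. Each $\zeta\tau$ is generic, so $\mathbf Y$ converges for $|t-\tau|<R_p$. The entries of $\x\mathbf Y$ are solutions of $\mathcal L$. They span all its solutions, because the $d$ rows $\theta^i(\x\mathbf Y)=(\nabla^i\x)\mathbf Y$ with $i<d$ are linearly independent over $\Omega((t-\tau))$. Thus $\mathcal L$ has generic radius at least $R_p$.

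The polynomial $\Phi$ has degree $rm$ and maps $\Z$ into $\Z_p$. So $\Phi(\theta)$ is a $\Z_p$-linear combination of the operators $\binom\theta n=t^n\partial^n/n!$ with $n\le rm$. We apply Theorem~\ref{thm:DR}, and we use $\partial^j=t^{-j}\theta(\theta-1)\cdots(\theta-j+1)$ to return to powers of $\theta$. This gives
\[
\|g_i\|\le E,\qquad\text{where } E=(rm+1)^\nu R_p^{-rm}\ge1\,.
\]
The $Q(\zeta t)$ are units of $\Z_p[[t]]$, so every Taylor coefficient of $B_i$ has absolute value at most $\|B_i\|\le E\|\Delta\|$.

\emph{Conclusion.} Let $T=\sum_{n<M+m}\Phi(n)u_nt^n$, which is a truncation of $\Phi(\theta)U$. Since $t^m$ divides the $B_i$, the coefficients of index less than $M+m$ on the right of \eqref{eq:key} only involve the $u_n$ with $n<M$. By \eqref{eq:u}, the coefficients of $\Delta T$ are therefore bounded by $E\|\Delta\|p^{-k}H_p$ below the index $M+m$, and by $\|\Delta\|H_p$ from that index on.

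Let $\rho=p^{-2k/(3M)}$, so that $\rho^{M+m}\le p^{-k}$. The norm $|\sum y_nt^n|_\rho=\max_n|y_n|_p\rho^n$ is multiplicative on $\Q_p[t]$. With \eqref{eq:deg}, we get
\[
\|\Delta\|\rho^{M/4}\cdot|\Phi(M)u_M|_p\,\rho^M\le|\Delta|_\rho|T|_\rho=|\Delta T|_\rho\le E\|\Delta\|p^{-k}H_p\,.
\]
As $\rho^{5M/4}=p^{-5k/6}$, this reads $|\Phi(M)u_M|_p\le EH_p\,p^{-k/6}$.

It remains to bound $|\Phi(M)|_p$ from below. For large $M$, the $m$ numbers $M-e_i-j$ with $0\le j<m$ are nonzero rationals with numerator $O(M)$. A power $p^l$ divides at most $\lfloor m/p^l\rfloor+1$ of them, and it divides none once it exceeds their numerators. Comparing with $m!$ gives $|\binom{M-e_i}{m}|_p\gg1/M$. Hence $|\Phi(M)|_p\gg M^{-r}$, and the lemma follows.
\end{proof}

\section{Proof of the quotient theorem for $G$-functions}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:G}]
Suppose that $h$ has finite height and is not $D$-finite. In particular $f\ne0$. Let $C_1$ be the constant of Lemma~\ref{lem:bound}. By Theorem~\ref{thm:ACK}, and since $f$ has finite height, there is a constant $C_2$ such that for all $M\ge1$,
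\[
\prod_{p\text{ good}}R_p^{-rM}H_p\le e^{C_2M}\,.
\]
By \eqref{eq:diverge}, we can choose a finite set $\mathcal P$ of good primes with
\begin{equation}\label{eq:choice}
\frac1{96\delta r}\sum_{p\in\mathcal P}\frac{\log p}p\ge C_1+C_2+1\,.
\end{equation}
Set $s=32\delta r\max\mathcal P$. We apply Lemma~\ref{lem:bound} and we let $D$ tend to infinity. Then $S$ is fixed, while $M\ge sD$ tends to infinity. Consider the sequence
\[
w_n=F_n\prod_{i<S}b_{n-i}=\sum_{j<S}X_j(n)\,a_{n-j}\prod_{i<S,\ i\ne j}b_{n-i}\,.
\]
It vanishes for $0\le n<M$. Let $p\in\mathcal P$. Expanding the products with \eqref{eq:b}, we write $w_n$ as a sum of terms $Y(n)\gamma^na_{n-j}$ with $j<S$, $\gamma\in\Z_p^\times$, $Y(\Z)\subseteq\Z_p$ and
\[
\deg Y\le D+S\max_i\deg P_i\le\frac M{32\delta rp}+O(1)\,.
\]
So Lemma~\ref{lem:main} applies when $D$ is large. Together with Lemma~\ref{lem:b} for the $S$ factors $b_{M-i}$, it gives
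\[
|F_M|_p\le e^{o(M)}R_p^{-rM}H_p\,p^{-M/(96\delta rp)}\,.
\]
We multiply these bounds over $p\in\mathcal P$. By \eqref{eq:choice},
\[
\prod_{p\in\mathcal P}|F_M|_p\le e^{-(C_1+1)M+o(M)}\,,
\]
which contradicts Lemma~\ref{lem:bound} for large $D$.
\end{proof}

\section{The case of algebraic series over a number field}\label{sec:nf}

Once $h$ is known to be $D$-finite, it can be expressed in terms of $f$. The argument is a standard one from difference algebra (see~\cite{vdPS}).

\begin{lemma}\label{lem:division}
If $h$ is $D$-finite, then there is a nonzero $P\in K[X]$ such that, up to a Laurent polynomial, $P(\theta)h$ is a linear combination of series $t^j(\theta^lf)(\gamma t)$ with $j\in\Z$, $l\ge0$ and $\gamma\in\Gamma$.
\end{lemma}
\begin{proof}
We identify two sequences if they agree for large $n$. The shift $\sigma$ is then an automorphism of the ring of sequences. Let $\mathcal R$ be the subring of finite sums $\sum_{\gamma\in\Gamma}y_\gamma(n)\gamma^n$ with $y_\gamma\in K(n)$. It is the group algebra of $\Gamma$ over $K(n)$, so it is a domain. Let $\mathcal A$ and $\mathcal C$ be the $\mathcal R$-modules generated by the $\sigma^ja$ and by the $\sigma^jc$, for $j\in\Z$. The ideal $I=\{y\in\mathcal R:y\,\mathcal C\subseteq\mathcal A\}$ is stable under $\sigma$. Since $c$ satisfies a recurrence over $K(n)$, finitely many $\sigma^jc$ generate $\mathcal C$. The product of the corresponding $\sigma^jb$ is a nonzero element of $I$.

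Take a nonzero $y\in I$ with as few terms as possible. Multiplying by a unit of $\mathcal R$, we may assume that $y_1=1$. Then $\sigma y-y\in I$ has fewer terms, so it is zero. That is, $\gamma y_\gamma(n+1)=y_\gamma(n)$ for all $\gamma$, which forces $y_\gamma=0$ for $\gamma\ne1$. Hence $1\in I$ and $c\in\mathcal A$. Clearing denominators gives the lemma.
\end{proof}

\begin{corollary}\label{cor:height}
Over a number field, suppose that $f$ is algebraic, that $g$ is rational, and that $h$ has finite height. Then $P(\theta)h$ is algebraic for some nonzero $P\in\Q[X]$ whose roots are all rational.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:G} and Lemma~\ref{lem:division}, $P(\theta)h$ is algebraic for some nonzero $P\in K[X]$. We remove the irrational roots of $P$ one at a time. For this, it suffices to show that if $u$ is a $G$-function and $(\theta-e)u$ is algebraic with $e\notin\Q$, then $u$ is algebraic.

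If not, then $u$ has infinitely many complex branches, because its minimal operator is Fuchsian. Two distinct branches have the same image under $\theta-e$, so their difference is a nonzero multiple of $t^e$. Then $e$ is an exponent of the minimal operator at $0$, which contradicts Theorem~\ref{thm:ACK}.
\end{proof}

The polynomial $P$ cannot be omitted, as $h=\sum t^n/(n+1)$ shows. Under the hypothesis of Conjecture~\ref{conj}, it is removed by the theorem of Andr\'e mentioned in the introduction.

\begin{theorem}[{\cite[VIII.1.3]{Andre}}]\label{thm:Andre}
If a power series has its coefficients in a finitely generated subring of a number field, and if its derivative is algebraic, then it is algebraic.
\end{theorem}

\begin{corollary}\label{cor:nf}
Conjecture~\ref{conj} holds over number fields.
\end{corollary}
\begin{proof}
The logarithmic Weil height of $c_n=a_n/b_n$ is $O(n)$, and $|c_n|_v\le1$ outside a fixed finite set of places. So $h$ has finite height and Corollary~\ref{cor:height} applies. Again, we remove one root of $P$ at a time. Suppose that $u$ has its coefficients in a finitely generated ring and that $w=(\theta+i/j)u$ is algebraic, with $i\in\Z$ and $j\ge1$. Then $\theta(t^iu(t^j))=jt^iw(t^j)$ is algebraic. Theorem~\ref{thm:Andre}, applied to $t^iu(t^j)$ without its polar part, shows that $u$ is algebraic.
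\end{proof}

\section{The case of an arbitrary field of characteristic zero}\label{sec:all}

As in the rational case~\cite{Rumely}, and as suggested in~\cite{Dimitrov}, we conclude by specialization. A \emph{specialization} of a finitely generated ring $A\subset\C$ is a homomorphism $\varphi:A\to\overline\Q$. We apply it to series coefficient by coefficient.

\begin{theorem}[{\cite[Theorem 7]{Rumely}}; see also \cite{CZ}]\label{thm:spec}
Let $A\subset\C$ be a finitely generated ring, let $\alpha\in A$ be nonzero, and let $H$ be a finitely generated torsion-free subgroup of $A^\times$. There is a specialization $\varphi$ that is injective on $H$ and satisfies $\varphi(\alpha)\ne0$.
\end{theorem}

Corollary~\ref{cor:nf} gives no bound that is uniform in $\varphi$, so we have to supply one. The \emph{complexity} of a function $u$ algebraic over $\C(t)$ is the least total degree of a nonzero polynomial that vanishes at $(t,u)$. It stays bounded under conjugation, under $\theta$, under $t\mapsto\beta t$, and under linear combinations with a bounded number of terms. It is bounded if and only if both the degree of $u$ over $\C(t)$ and the number of its poles, counted with multiplicity, are bounded.

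\begin{lemma}\label{lem:lift}
Let $u\in A[[t]]$ and $d\ge1$. Suppose that for all $N$ and all nonzero $\alpha\in A$, there is a specialization $\varphi$ with $\varphi(\alpha)\ne0$ such that $\varphi(u)$ agrees modulo $t^N$ with a power series of complexity at most $d$. Then $u$ is algebraic.
\end{lemma}
\begin{proof}
Otherwise the series $t^iu^j$ with $i+j\le d$ are linearly independent. For some $N$, the matrix of their first $N$ coefficients then has a nonzero minor $\alpha$ of full size. This $N$ and this $\alpha$ contradict the hypothesis.
\end{proof}

Let $\Sing(u)$ be the set of points of $\C^\times$ at which some branch of the algebraic function $u$ is not holomorphic. We have $\Sing(u_1+u_2)\subseteq\Sing(u_1)\cup\Sing(u_2)$ and $\Sing(u(\beta t))=\beta^{-1}\Sing(u)$. For a nonzero polynomial $P$, we also have $\Sing(P(\theta)u)=\Sing(u)$, since the operator $P(\theta)$ has no singular point in $\C^\times$.

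\begin{lemma}\label{lem:separate}
Let $y,z\in\C[[t]]$ be algebraic, with $\Sing(y)\cap\Sing(z)=\emptyset$. Then $y$ is the sum of a polynomial and of a power series whose complexity is bounded in terms of the complexity of $y-z$.
\end{lemma}
\begin{proof}
Consider the Galois closure of $\C(t,y,z)$ over $\C(t)$, inside the field of Puiseux series at $0$. Let $J$ be the subgroup of its Galois group generated by all the inertia groups above $\Sing(z)$ and by the monodromy of Puiseux series around $0$. This group fixes $y$. Let $z'$ be the average of $z$ over $J$. It is unramified above $\C^\times$, so it lies in $\C(t^{1/l})$ for some $l$. It is also fixed by the monodromy around $0$, so $z'\in\C(t)$.

Now $y-z'$ is an average of conjugates of $y-z$, so it has bounded complexity. The finite poles of $z'$ lie in $\Sing(z)\cup\{0\}$. At each of these points $y$ has a holomorphic branch, so they are poles of $y-z'$ of the same order. Hence $z'$ is the sum of a polynomial and of a rational function $z''$ of bounded degree. The series $y-z'+z''$ has the required properties.
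\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The data generate a finitely generated field, which we embed in $\C$. Choose an injective homomorphism $\lambda:\Gamma\to\mathbb R$, and order the roots so that $\lambda(\beta_1)<\cdots<\lambda(\beta_q)$. After dividing $a_n$ and $b_n$ by $\beta_1^n$ and rescaling $\lambda$, we may assume that $\beta_1=1$ and $\lambda(\beta_i)\ge1$ for $i\ge2$.

Let $\Pi\in\C[t]$ be the product of the discriminant and of the leading coefficient of the minimal polynomial of $f$. Let $Z$ be the set of nonzero roots of $\Pi$. We extend $\lambda$ to the group $H$ generated by $\Gamma$ and $Z$, and we choose $T>0$ with $\lambda(Z)\subseteq[-T,T]$. Fix an integer $\kappa>2T$, write $b_n=P_1(n)-\varepsilon_n$, and set
\[
y=\sum_{n\ge0} P_1(n)^\kappa c_nt^n,\qquad z=\sum_{n\ge0}\varepsilon_n^\kappa c_nt^n\,.
\]
The $n$-th coefficient of $y-z$ is $a_n\sum_{i<\kappa}P_1(n)^i\varepsilon_n^{\kappa-1-i}$, so $y-z$ is algebraic. This is the geometric series of the dominant root method, with $\lambda$ in the place of an absolute value.

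\emph{The series $y$ is algebraic.} Let $A$ be a finitely generated ring that contains the $c_n$, the group $H$, the coefficients and roots of the $P_i$, and the coefficients of the minimal polynomials of $f$ and $y-z$. Consider the specializations $\varphi$ that are injective on a fixed torsion-free subgroup of finite index of $H$, and that kill no nonzero coefficient of $\Pi$, of the $P_i$ or of these minimal polynomials. By Theorem~\ref{thm:spec}, we may also ask that $\varphi(\alpha)\ne0$ for any given nonzero $\alpha\in A$. Below, ``bounded'' means bounded independently of $\varphi$.

The kernel of $\varphi$ on $H$ is torsion. So $\varphi$ is injective on $\Gamma$, and $\lambda$ induces a homomorphism on $\varphi(H)$. We extend it to $\C^\times$ and still call it $\lambda$. By the Skolem--Mahler--Lech theorem, $\varphi(b_n)\ne0$ for large $n$. By Corollary~\ref{cor:nf}, $\varphi(h)$ is algebraic, and hence so are $\varphi(y)$ and $\varphi(z)$. Moreover $\Sing(\varphi(f))\subseteq\varphi(Z)$. We specialize the identity
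\[
\sum_{i=1}^qP_i(\theta)\,h(\beta_it)=f\,.
\]
If $\xi\in\Sing(\varphi(h))$ maximizes $\lambda$, then $\xi$ is singular for the first term only, so $\xi\in\varphi(Z)$. If $\xi$ minimizes $\lambda$, then $\xi/\varphi(\beta_q)$ is singular for the last term only, so it lies in $\varphi(Z)$. It follows that $|\lambda|\le T$ on $\Sing(\varphi(h))=\Sing(\varphi(y))$. The series $z$ is a sum of terms $Y(\theta)h(\gamma t)$ with $\lambda(\gamma)\ge\kappa$, so $\lambda\le T-\kappa<-T$ on $\Sing(\varphi(z))$. The two singular sets are therefore disjoint.

By Lemma~\ref{lem:separate}, there is a power series $y'$ of bounded complexity such that $y'-\varphi(y)$ is a polynomial. Then
\[
\sum_{n\ge0}\varphi(b_n)\bigl(y'_n-\varphi(y_n)\bigr)t^n=\sum_{n\ge0}\varphi(b_n)y'_nt^n-\varphi\bigl(P_1(\theta)^\kappa f\bigr)
\]
is a polynomial of bounded complexity, hence of bounded degree. After changing a bounded number of initial coefficients of $y'$, we thus have $y'_n=\varphi(y_n)$ whenever $\varphi(b_n)\ne0$. Given $N$ and $\alpha$, we can choose $\varphi$ with $\varphi(\alpha b_0\cdots b_N)\ne0$. By Lemma~\ref{lem:lift}, $y=P_1(\theta)^\kappa h$ is algebraic.

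\emph{The series $h$ is algebraic.} It remains to show that if $u\in A[[t]]$ and $e\in A$ are such that $w=(\theta-e)u$ is algebraic, then $u$ is algebraic. Enlarge $A$ to contain the coefficients of an equation of $w$. Given a nonzero $\alpha\in A$, choose a specialization $\varphi$ that kills neither $\alpha$ nor this equation, and such that $\varphi(e)\notin\Q$ if $e\notin\Q$. The last condition is automatic when $e$ is algebraic. When $e$ is transcendental it can be met, since $\varphi(e)$ can take all but finitely many values of $\overline\Q$.

By Corollary~\ref{cor:nf} with $b_n=n-\varphi(e)$, the series $\varphi(u)$ is algebraic. The average of its conjugates over the field $\mathcal F=\C(t,\varphi(w))\subset\C((t))$ has the same image under $\theta-\varphi(e)$. So the two differ by a monomial or by zero, and $\varphi(u)\in\mathcal F$. Above $\C^\times$, the operator $\theta-\varphi(e)$ increases the order of every pole. Above $0$ and $\infty$, it preserves the leading Puiseux exponent unless this exponent is $\varphi(e)$, which can only happen if $\varphi(e)=e\in\Q$. Hence $\varphi(u)$ has a bounded number of poles, counted with multiplicity, and so it has bounded complexity. By Lemma~\ref{lem:lift}, $u$ is algebraic.
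\end{proof}

\section{Possible further improvement}

Conjecture~\ref{conj} is also stated in~\cite{Dimitrov} for fields of positive characteristic, and we prove nothing in that case. The sum \eqref{eq:diverge} still diverges over a global function field, but Lemma~\ref{lem:b} fails there, and the proof of Lemma~\ref{lem:main} relies on differential equations in characteristic zero.

Dimitrov also conjectures that Theorem~\ref{thm:G} holds when $g$ is any $G$-function. Our argument needs a product of many shifts of $(b_n)$ to be, modulo $p^k$, about as simple as $(b_n)$ itself. We do not know a substitute for this property when $g$ is not rational.

Finally, one may ask for a version of Theorem~\ref{thm:main} in which only infinitely many of the $c_n$ lie in a finitely generated ring, in the spirit of~\cite{CZ}. Lemma~\ref{lem:bound} uses all the $c_n$ in a long interval, so this would require a different auxiliary number.

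\end{document}
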